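# TRACY–WIDOM FLUCTUATIONS FOR BALLISTIC RANDOM WALKS IN A PLANAR RANDOM ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

We consider nearest-neighbor random walks in a static, i.i.d., uniformly elliptic environment on $\mathbb Z^2$, under Sznitman's condition (T). We study the quenched probability of reaching a line at distance $L$ with a transverse deviation $z$. For $z$ between $L^{3/4}$ and $L^{3/4+\varepsilon}$, we prove that its logarithm is described by the KPZ equation, up to an error tending to zero. Its fluctuations therefore follow the GUE Tracy–Widom law when $z\gg L^{3/4}$, provided a noise coefficient is positive. Positivity holds for every walk whose local drifts point forward and are not all parallel. Neither exact solvability nor small disorder is assumed.

For ballistic random walks in random environment (RWRE), the law of large numbers and the central limit theorems are well understood [6, 14, 16, 17]. Precise information on the effect of the disorder is much scarcer. Sabot [15] computed its leading mean effect, by expanding the velocity at low disorder. The present paper concerns its fluctuations. In the plane, the logarithm of a small quenched probability is conjectured to belong to the Kardar–Parisi–Zhang (KPZ) class (cf. [8]). We prove this in a polynomial range of moderate deviations.

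Most earlier results concern directed walks, which never see the same environment twice. Barraquand and Corwin [4] obtained the Tracy–Widom law for the solvable Beta walk (see also [10]). The crossover at deviations of order $L^{3/4}$ was predicted in [5]. Convergence to the KPZ equation at that scale was proved for general space-time environments by Das, Drillick and Parekh [7] and by Parekh [11]. For a static environment, Yilmaz and Zeitouni [18] showed that the quenched and averaged rate functions differ for a class of planar walks. Groisman, Ramírez, Saglietti and Zaninovich [8] recently obtained random matrix statistics for deviations very close to a coordinate axis. A static white-noise potential was treated in [12]. To our knowledge, neither the KPZ equation nor the Tracy–Widom law had been obtained for a static RWRE away from the axes.

Our proof uses the regeneration structure of [17], in the manner of the renewal approach to polymers [9]. The comparison with the stochastic heat equation is in the spirit of the intermediate disorder limit [1]. To go beyond $L^{3/4}$, we replace the environment by white noise one slab at a time. Replacement arguments have been used for polymers, with a solvable discrete model as reference, in [13].

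**1. Statement of the results.** We write sites as $(k,y)$ and call $\{k\}\times\mathbb Z$ column $k$. The transition vectors $\omega(x,\cdot)$ are i.i.d. with law $\nu$, and are bounded below by some $\kappa>0$. We write $P^\omega_x,E^\omega_x$ for the quenched law and expectation. We use $\mathbb P,\mathbb E$ both for the environment and for the annealed law. Let $T_k$ be the hitting time of column $k$, and $Y_k$ the second coordinate of the walk at that time.

A column $k$ to the right of the starting point is a *cut* if the walk stays in the columns $\ge k$ after $T_k$. The cuts divide the path into *pieces*. The *radius* $r(\pi)$ of a finite path $\pi$ is its maximal sup-norm distance from its starting point. We make the following assumption.

(T) The walk is transient in direction $e_1$, and the radius of its first piece has an exponential moment.

This is Sznitman's condition [16], up to the choice of the axis. Let $\mathcal N$ be the event that the walk never goes to the left of its starting column. Under the annealed law, the pieces are independent. All but the first have the law of the first piece given $\mathcal N$ [17]. If $(h,y)$ is the displacement of that piece, the equation

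$$\mathbb E\big[e^{\vartheta y-\psi(\vartheta)h}\,\big|\,\mathcal N\big]=1$$

defines an analytic function $\psi$ near $0$. The slope of the velocity is $a=\psi'(0)$, and we set $D=\psi''(0)>0$.

Let $Z$ solve $\partial_TZ=\frac12\partial_X^2Z+Z\xi$, $Z(0,\cdot)=\delta_0$, where $\xi$ is space-time white noise. We set

$$\mathcal H_T=\log\big(\sqrt{2\pi T}\,Z(T,0)\big),\qquad \mathcal H_0=0.$$

This is the narrow-wedge solution of the KPZ equation. By [3], $(\mathcal H_T+T/24)/(T/2)^{1/3}$ converges to the GUE Tracy–Widom law as $T\to\infty$.

THEOREM 1. *Assume* (T).

(i) *The limit*
$$\sigma^2=\sqrt{\pi D}\,\lim_{k\to\infty}k^{-1/2}\,\mathrm{Var}\big(E_0^\omega Y_k\big)$$
*exists and is finite.*

(ii) *There is an absolute constant $\varepsilon>0$ with the following property. Let $z=z_L$ satisfy $c_0L^{3/4}\le z\le L^{3/4+\varepsilon}$ for some $c_0>0$, and set*
$$T=\frac{\sigma^4z^4}{D^5L^3},\qquad R_L=\frac{P_0^\omega(Y_L\ge aL+z)}{\mathbb P(Y_L\ge aL+z)}.$$
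*For each $L$, the environment can be coupled with a copy of $\mathcal H_T$ so that $\log R_L-\mathcal H_T\to0$ in probability.*

COROLLARY 1. *If $z/L^{3/4}\to x\in(0,\infty)$, then $\log R_L$ converges in law to $\mathcal H_{\sigma^4x^4/D^5}$. If $\sigma>0$ and $L^{3/4}\ll z\le L^{3/4+\varepsilon}$, then*
$$\frac{\log R_L+T/24}{(T/2)^{1/3}}$$
*converges in law to the GUE Tracy–Widom distribution.*

PROPOSITION 1. *Suppose that the drift $\sum_e p(e)e$ has a positive first coordinate for every $p$ in the support of $\nu$. Then $\sigma>0$ if and only if these drifts are not all parallel.*

REMARK 1. The hypothesis of Proposition 1 implies (T). Theorem 1 covers the environments $p_0+\gamma\xi$ of [15] for small $\gamma$, since Kalikow's condition is verified there. When $p_0$ has a drift, Proposition 1 also applies. An arbitrarily weak disorder in the direction of the drift then produces Tracy–Widom fluctuations.

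REMARK 2. Our $\varepsilon$ is very small, and deviations of order $L$ remain open. Theorem 1 includes nestling walks, but for those we give no explicit criterion for $\sigma>0$.

*Heuristic interpretation.* A deviation $z$ corresponds to an exponential tilt $s\approx z/(DL)$. To first order, crossing a thin slab multiplies the tilted weight by $1+s\eta$, where $\eta$ is the fluctuation of the quenched mean displacement. At large scales, $\eta$ is a white noise of intensity $\sigma$. Its effect is of order one after $s^{-4}$ columns, which gives the threshold $L^{3/4}$.

Section 2 proves Proposition 1. Sections 3 and 4 give second-moment estimates. In Section 5 we construct the white noise and prove Theorem 1(i). Section 6 treats one slab, and Section 7 completes the proof.

For $k\ge1$, $\mathcal F_k$ is generated by the environment in the columns $<k$, and $\mathcal F_0$ is trivial. We write $\mathbb E_k=\mathbb E[\,\cdot\mid\mathcal F_k]$. The norm of $L^2(\mathbb P)$ is $\|\cdot\|$, and $\|\cdot\|_2$ is that of $\ell^2(\mathbb Z)$ or $L^2(\mathbb R)$. Constants $c,C$ depend only on $\nu$.

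**2. Positivity of the noise.** We prove Proposition 1, using the annealed estimates of Lemma 1 below. Set $\varphi(p)=\sum_ep(e)(e\cdot e_2-a\,e\cdot e_1)$. If the drifts are parallel, then $\varphi=0$ on the support. In that case $X\cdot e_2-aX\cdot e_1$ is a quenched martingale, so $E_0^\omega Y_k=ak$ and $\sigma=0$.

Otherwise we may suppose that $\varphi\ge\varphi_0>0$ on a set $U$ with $\nu(U)>0$. Let $\mathcal P$ be the event that $\omega(x)\in U$ throughout the box
$$B=[k,k+R)\times[y_0-N,y_0+N],$$
and let $f=1_{\mathcal P}/\mathbb P(\mathcal P)-1$. For the walk started at $(k,y)$, let $h'$ be the first cut $\ge k+R$. Set
$$\mathcal D=Y_{h'}-y-a(h'-k),\qquad \chi(y)=\mathbb E_k\big[f\,E^\omega_{(k,y)}\mathcal D\big].$$
By Lemma 1, $\mathbb E[Y_t-at\mid\mathcal N]$ converges exponentially fast. For $n/4\le k\le n/2$, the renewal property therefore gives
$$\mathrm{Cov}(f,E_0^\omega Y_n)=\sum_y\mathbb E\big[P_0^\omega(Y_k=y)\chi(y)\big]+O(e^{-cn}).$$

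The first coordinate has a uniformly positive drift. Hence backtracking and the distance to the next cut have exponential tails, uniformly in the environment. Given $\mathcal F_k$, the mean of $\mathcal D$ is then $O(1)$, by Wald's identity. Given $\mathcal F_k$ and $\mathcal P$, it is at least $\varphi_0R-C$ when $|y-y_0|\le N-CR$. Couple the conditioned and unconditioned walks until they hit $B$. We obtain the deterministic bounds
$$\chi(y)\ge\varphi_0R-C\quad\text{if }|y-y_0|\le N-CR,$$
$$|\chi(y)|\le CR\,e^{-c(|y-y_0|-N-CR)_+}\quad\text{for all }y.$$

Fix $R$, and then $N$, so that the resulting lower bounds have a positive sum over $y$. The annealed local limit theorem gives $\mathrm{Cov}(f,E_0^\omega Y_n)\ge cn^{-1/2}$ when $|y_0-ak|\le\sqrt n$. There are at least $cn^{3/2}$ disjoint boxes of this kind, and their variables $f$ are independent. Bessel's inequality gives $\mathrm{Var}(E_0^\omega Y_n)\ge c\sqrt n$. □

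**3. Renewal estimates.** Let $\theta$ be small and real, and let $|q|\le\pi$. We put $\vartheta=\theta+iq$ and, for small $q$, $\lambda(q)=\psi(\vartheta)-\psi(\theta)$. We set
$$\mu_k(y)=e^{\theta y-k\psi(\theta)}P_0^\omega(Y_k=y),\qquad \hat\mu_k(q)=\sum_y\mu_k(y)e^{iqy},$$
$$I_k=\mathbb E\|\mu_k\|_2^2,\qquad A_t(q)=\mathbb E\big[e^{\vartheta Y_t-t\psi(\theta)}\,\big|\,\mathcal N\big].$$

LEMMA 1. *We have $|A_t(q)|\le Ce^{-cq^2t}$. For $|q|\le c$,*
$$A_t(q)=(1+O(|\vartheta|))\,e^{t\lambda(q)}+O(|\vartheta|e^{-ct}),$$
*where the first factor does not depend on $t$. The same holds for $\mathbb E\hat\mu_t(q)$.*

PROOF. The generating function in $\zeta$ of $\mathbb E[e^{\vartheta Y_t}\mid\mathcal N]$ is
$$\frac{\mathbb E\big[\sum_{t<h}e^{\vartheta Y_t}\zeta^t\mid\mathcal N\big]}{1-\mathbb E[e^{\vartheta y}\zeta^h\mid\mathcal N]}.$$
By (T), the numerator and denominator are analytic for $|\zeta|<e^c$ and $|\theta|<c$. Pieces with $h=1$ and $y=0$ or $1$ have positive probability. So, for $\theta=0$ and $|\zeta|\le1$, the denominator vanishes only at $(\zeta,q)=(1,0)$, where the zero is simple.

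The estimates follow by taking the residue at $e^{-\psi(\vartheta)}$. The remainder is analytic in $\vartheta$ and vanishes at $0$, which gives the factor $|\vartheta|$. Adding the first piece gives the unconditioned statement. □

In particular, $|A_{t+1}-A_t|\le C|\vartheta|e^{-cq^2t}$. Fourier inversion gives the local limit theorem for $\mathbb E\mu_t$. Varying $\theta$ gives
$$\sum_{|y-t\psi'(\theta)|\ge x}\mathbb E\mu_t(y)\le Ce^{-c\min(x^2/t,\,x)}.\tag{1}$$

We shall often *split at the last cut $h\le l$*. The path is then an arbitrary path stopped at $T_h$, of tilted weight $\mu_h$, followed by a path in $\mathcal N$ with no cut in $(h,l]$. The second part sees only the columns $\ge h$. If there is no such cut, we take $h=0$ and drop the condition $\mathcal N$.

For a finite path $\pi$, we denote its quenched and annealed probabilities by $P^\omega(\pi)$ and $\mathbb P(\pi)$. We write $\pi+y$ for its vertical translate.

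LEMMA 2. *Let $h\le l<l'$. Let $\Pi$ be a set of paths from $(h,0)$, lying in the columns $\ge h$, each stopped at its first visit to some column $>h$. Given numbers $\Phi_y(\pi)$, set $S(y)=\sum_{\pi\in\Pi}P^\omega(\pi+y)\Phi_y(\pi)$. If the $\alpha(y)$ are $\mathcal F_h$-measurable, then*
$$\Big\|\sum_y\alpha(y)(\mathbb E_{l'}-\mathbb E_l)S(y)\Big\|\le C\sum_{r\ge1}r\Big(\sum_y\mathbb E|\alpha(y)|^2\sum_{r(\pi)=r}\mathbb P(\pi)|\Phi_y(\pi)|^2\Big)^{1/2}.$$
*If $h=0$ and $\alpha=\delta_0$, the paths may also visit negative columns.*

PROOF. By the triangle inequality, we may assume that all paths have radius $r$. The variables $(\mathbb E_{l'}-\mathbb E_l)S(y)$ are then centered, $2r$-dependent and independent of $\mathcal F_h$. There are at most $r$ final columns, so $\sum_\pi P^\omega(\pi)\le r$. The Cauchy–Schwarz inequality gives $\|S(y)\|^2\le r\sum_\pi\mathbb P(\pi)|\Phi_y(\pi)|^2$. □

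For $F\in\ell^2(\mathbb Z)$, we write $\tilde F(q)=\sum_yF(y)e^{-iqy}$.

LEMMA 3. *For $l<k$,*
$$\|(\mathbb E_{l+1}-\mathbb E_l)\hat\mu_k(q)\|^2\le C|\vartheta|^2e^{-cq^2(k-l)}\sum_{h\le l}e^{-c(l-h)}I_h,$$
$$\|(\mathbb E_{l+1}-\mathbb E_l)\langle\mu_k,F\rangle\|^2\le C\sum_{h\le l}e^{-c(l-h)}\sup_y\|\mu_h(y)\|^2\int|\vartheta|^2e^{-cq^2(k-l)}|\tilde F(q)|^2\,dq.$$

PROOF. Let $h$ be the last cut $\le l$, and $h'$ the next cut. Under $\mathbb E_{l+1}$, the part of the path after $T_{h'}$ is averaged into a factor $\mathbb P(\mathcal N)A_{k-h'}$. We may also subtract $A_{k-l}\hat\mu_l(q)$, which is $\mathcal F_l$-measurable. The first increment therefore equals
$$\mathbb P(\mathcal N)\sum_{h\le l}\sum_y\mu_h(y)e^{iqy}\,(\mathbb E_{l+1}-\mathbb E_l)\sum_\pi P^\omega(\pi+y)\Phi(\pi).\tag{2}$$
Here $\pi$ runs over the pieces from $(h,0)$ that end in a column $h'>l$, and
$$\Phi(\pi)=e^{\vartheta Y_{h'}-(h'-h)\psi(\theta)}A_{k-h'}-e^{\vartheta Y_l-(l-h)\psi(\theta)}A_{k-l}.\tag{3}$$
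If $h'>k$, the first term of (3) is replaced by $e^{\vartheta Y_k-(k-h)\psi(\theta)}$.

By Lemma 1,
$$|\Phi(\pi)|\le C|\vartheta|e^{-cq^2(k-l)}e^{c'r(\pi)},$$
where $c'$ can be made as small as we wish by decreasing $c$ and $|\theta|$. Since $r(\pi)>l-h$, Lemma 2 and (T) give the first bound.

For the second bound, replace $e^{iqy}\Phi$ by $\Phi_y=\frac1{2\pi}\int\tilde F(q)e^{iqy}\Phi\,dq$. For each $\pi$, the sum $\sum_y|\Phi_y(\pi)|^2$ is bounded by Plancherel's identity. □

**4. The overlap of two walks.** The factor $q^2$ in Lemma 3 comes with no small constant, since the disorder is not weak. The quenched central limit theorem supplies the missing smallness.

LEMMA 4. *For $|\theta|\le c$ and $k\le c\theta^{-4}$,*
$$I_k\le\frac C{\sqrt{k+1}},\qquad \mathrm{Var}\,\hat\mu_k(q)\le\frac{C(1+\theta^2/q^2)}{\sqrt{k+1}},\qquad \sup_y\|\mu_k(y)\|^2\le\frac C{k+1}.$$

PROOF. *Step* 1. Under (T), regeneration times have all moments [16]. The quenched invariance principle therefore holds, with a nondegenerate covariance [6, 14]. In particular, $\max_yP_0^\omega(Y_t=y)\to0$ almost surely, so that
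$$\epsilon_R:=\sup_{t\ge R}\ \mathbb E\sum_yP_0^\omega(Y_t=y)^2\longrightarrow0\qquad(R\to\infty).$$
Let $R$ be large and $|\theta|\le1/R$. Splitting at the last cut $h\le k$, we write
$$\mu_{k+R}(y')=\sum_{h\le k}\sum_y\mu_h(y)\gamma_h(y,y').$$
The kernel $\gamma_h\ge0$ is translation invariant in law, and independent of $\mu_h$.

Put $u=k-h$. The quantity $\Gamma_h(x)=\mathbb E\sum_{y'}\gamma_h(0,y')\gamma_h(x,y')$ is the tilted probability of an event for two walks in the same environment. On this event, their first pieces have length $>u$, and they enter column $k+R$ at the same point. Its untilted probability is bounded by each of
$$\epsilon_R,\qquad Ce^{-cu},\qquad Ce^{-c\min(x^2/(R+u),\,|x|)}.$$
These bounds come from the Cauchy–Schwarz inequality, (T) and (1), respectively. Hölder's inequality then gives
$$\Gamma_h(x)\le C\epsilon_R^c\,e^{-cu}e^{-c|x|/\sqrt R}.$$

The last factor is dominated by a sum of shifted Fejér kernels, with spectrum in $|q|\le R^{-1/2}$ and total mass at most $C\sqrt R$. Since $\mu_h\ge0$, we get
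$$I_{k+R}^{1/2}\le C\epsilon_R^cR^{1/4}\sum_{h\le k}e^{-c(k-h)}J_h^{1/2},\qquad J_h=\int_{|q|\le R^{-1/2}}\|\hat\mu_h(q)\|^2dq.\tag{4}$$

*Step* 2. Summing the orthogonal increments of Lemma 3 gives
$$\mathrm{Var}\,\hat\mu_k(q)\le C(\theta^2+q^2)\sum_{l<k}e^{-cq^2(k-l)}I_l.\tag{5}$$
Let $Q=\max_{k\le K}\sqrt{k+1}\,I_k$. For $k\le K$, Lemma 1 and (5) give
$$J_k\le\frac C{\sqrt{k+1}}+CQ\sum_{l<k}\frac{\theta^2(k-l)^{-1/2}+(k-l+R)^{-3/2}}{\sqrt{l+1}}\le\frac{C(1+Q\theta^2\sqrt K+QR^{-1/2})}{\sqrt{k+1}}.$$
Insert this in (4) for $k\ge R$, and bound $I_k$ by a constant for $k\le2R$. We obtain
$$Q\le C_R+C\epsilon_R^c\big(1+\theta^2\sqrt{RK}\big)Q,$$
with $C$ independent of $R$. Fix $R$ large, and then require $\theta^4K\le1/R$. This proves the first estimate. The second follows from (5).

*Step* 3. Split $\mu_k(y')$ at the last cut $h\le k/2$, and denote the kernels again by $\gamma_h$. The Cauchy–Schwarz inequality and translation invariance give
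$$\Big\|\sum_y\mu_h(y)\gamma_h(y,y')\Big\|^2\le I_h\,\mathbb E\|\gamma_h(0,\cdot)\|_2^2.$$
Now split $\gamma_h$ at the end $(h',x)$ of its first piece, where $h'>k/2$. The tilted quenched weight of that piece has $L^2$ norm at most $Ce^{-c(h'-h+|x|)}$. The remainder of the path is independent of it, and contributes at most $I_{k-h'}^{1/2}$. First pieces ending beyond column $k$ contribute $Ce^{-c(k-h)}$. Hence
$$\mathbb E\|\gamma_h(0,\cdot)\|_2^2\le Ce^{-c(k/2-h)}(k+1)^{-1/2}.$$
Summing over $h$ gives the last estimate. □

Taking $\theta=0$ in (5), dividing by $q^2$ and letting $q\to0$, we also obtain
$$\mathrm{Var}(E_0^\omega Y_k)\le C\sqrt k.\tag{6}$$

**5. Construction of the white noise.** Let $m$ be large, $g=\lceil\log^2m\rceil$ and $\Lambda=m^{50}$. We call the columns $[jm,(j+1)m)$ *period $j$*, and write $b=jm+g$ and $b'=(j+1)m$.

Let $jm\le h\le b$. For the walk started at $(h,y)$, let $h'$ be the first cut $\ge b'$. Let $\mathcal A_h$ be the event that:

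- $\mathcal N$ holds and there is no cut in $(h,b]$;
- $h'\le b'+g$;
- until $T_{h'}$, the walk stays within vertical distance $g\sqrt m$ of the line of slope $a$ through $(h,y)$.

The last two conditions fail with probability smaller than any power of $m$. We define
$$\eta_{j,h}(y)=(\mathbb E_{b'}-\mathbb E_b)\,E^\omega_{(h,y)}\big[Y_{h'}-Y_b-a(h'-b);\,\mathcal A_h\big],\qquad \eta_j=\sum_{h=jm}^b\eta_{j,h}.$$
The field $\eta_{j,h}$ depends only on the columns $[h,b')$. It is centered, stationary in $y$, and $3g\sqrt m$-dependent. The fields $\eta_j$ are i.i.d. in $j$, and $|\eta_j|\le m$. We set
$$\sigma_m^2=m^{-1}\sum_y\mathbb E[\eta_j(0)\eta_j(y)].$$

LEMMA 5. (i) *We have $\|\eta_{j,h}(y)\|^2\le g^C\sqrt m$. The spectral density of $\eta_{j,h}$ is at most $g^Cm$.*

(ii) *There is a white noise $\xi$ on $\mathbb R_+\times\mathbb R$ whose restriction to period $j$ is a function of the environment in that period and of independent auxiliary variables. For every $G\in L^2(\mathbb R)$ with spectrum in $[-2/\Lambda,2/\Lambda]$, it satisfies*
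$$\Big\|\sum_yG(y)\eta_j(y)-\sigma_m\int_{jm}^{(j+1)m}\!\!\int G(y)\,\xi(dt,dy)\Big\|^2\le\frac Cm\|G\|_2^2.$$

PROOF. (i) Outside an event of probability smaller than any power of $m$, the following hold. The event $\mathcal A_h$ agrees with an event determined by the path up to $T_{b+g}$. This part of the path has radius at most $Cg^2$. Finally, $Y_{h'}-ah'$ is within $Cg^2$ of $Y_{b'}-ab'$.

We apply the Markov property at $T_{b+g}$. Up to an error that is $o(1)$ in $L^2$, the quenched expectation defining $\eta_{j,h}(y)$ is bounded by
$$Cg^2+\sum_{|y'-y|\le Cg^2}\big|E^\omega_{(b+g,y')}Y_{b'}-y'-a(b'-b-g)\big|.$$
Each term of the sum has norm at most $Cm^{1/4}$, by (6) and Lemma 1. The bound on the spectral density follows from the range of dependence.

(ii) Put $w=m^{40}$. Divide $\mathbb Z$ into cells of length $w$, and each cell into intervals of length $w^{1/4}$. Delete the last $m$ points of each interval. The sums of $\eta_j$ over the shortened intervals are i.i.d. They are bounded by $mw^{1/4}$ and have variance $w^{1/4}m\sigma_m^2+O(m^4)$.

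By Skorokhod's embedding, a sum of $N$ i.i.d. centered variables $X$ can be coupled to a Gaussian of the same variance, with mean square error at most $C(N\,\mathbb EX^4)^{1/2}$. The sum of $\eta_j$ over a cell is therefore within mean square distance $Cm^4w^{7/8}$ of a Gaussian of variance $wm\sigma_m^2$. We build this Gaussian from the shortened intervals of that cell and auxiliary variables. The Gaussians are then independent, and the errors are centered and 1-dependent.

Choose $\xi$ so that these Gaussians are the integrals of $\sigma_m\xi$ over the corresponding rectangles. By Bernstein's inequality, replacing $G$ by its value at the left end of each cell changes it by at most $C(w/\Lambda)\|G\|_2$, both in $\ell^2$ and in $L^2$. Also, $\sum_i|G(iw)|^2\le C\|G\|_2^2/w$. The total squared error is thus at most $Cm^4(w^{-1/8}+w^2\Lambda^{-2})\|G\|_2^2$. □

Let $\mathcal G_j$ be generated by $\mathcal F_{jm}$ and the auxiliary variables of the earlier periods. Let $u_h\in L^2(\mathbb R)$ be the function whose Fourier transform is $\hat\mu_h1_{|q|\le1/\Lambda}$. For functions with spectrum in $[-1/\Lambda,1/\Lambda]$, the $\ell^2$ and $L^2$ norms agree.

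LEMMA 6. *Let $|\theta|,|q|\le1/\Lambda$, $jm\ge\Lambda^3$ and $(j+2)m\le k\le c\theta^{-4}$. Let $U$ be a $\mathcal G_j$-measurable function with spectrum in $[-1/\Lambda,1/\Lambda]$. Then*
$$\Big\|(\mathbb E_{(j+1)m}-\mathbb E_{jm})\hat\mu_k(q)-\vartheta e^{(k-jm)\lambda(q)}\sigma_m\int_{jm}^{(j+1)m}\!\!\int U(y)e^{iqy}\,\xi(dt,dy)\Big\|^2$$
$$\le Cm|\vartheta|^2e^{-cq^2(k-jm)}\Big(\frac{m^{-1/3}}{\sqrt{jm}}+g^C\max_{jm\le h\le b}\mathbb E\|u_h-U\|_2^2\Big).$$

PROOF. The $g$ columns in $[jm,b)$ give an admissible error, by Lemmas 3 and 4. For $(\mathbb E_{b'}-\mathbb E_b)\hat\mu_k$, formula (2) holds with $l=b$ and with $\mathbb E_{b'}$ in place of $\mathbb E_{l+1}$. Now $\pi$ is the path from the last cut $h\le b$ to the first cut $h'\ge b'$. Lemma 1 gives
$$|\Phi(\pi)|\le C|\vartheta|\,r(\pi)e^{C|\vartheta|r(\pi)}e^{-cq^2(k-jm)}.$$

The paths with $h<jm$ have total annealed weight at most $Ce^{-c(b-h)}$ for each $h$. The paths that violate the last two conditions of $\mathcal A_h$ have weight smaller than any power of $m$. In both cases, the radius has exponential tails beyond $C(b'-h)$. Lemma 2 allows us to discard these paths.

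On the remaining paths, $r(\pi)\le Cm$. Lemma 1 and a Taylor expansion give
$$\Phi(\pi)=\vartheta e^{(k-jm)\lambda(q)}\big(Y_{h'}-Y_b-a(h'-b)\big)+O\big(|\vartheta|e^{-cq^2(k-jm)}m^2/\Lambda\big).$$
The remainder is again admissible, by Lemma 2. We are left with
$$\vartheta e^{(k-jm)\lambda(q)}\sum_{h=jm}^b\sum_y\mu_h(y)e^{iqy}\eta_{j,h}(y).$$

For each $h$, the field $\eta_{j,h}$ is independent of $(\mu_h,U)$. Let $v_h$ be its spectral density. Replacing $\mu_h$ by $u_h$ in the inner sum produces a squared error
$$\frac1{2\pi}\int_{|q'|>1/\Lambda}v_h(q+q')\|\hat\mu_h(q')\|^2dq'\le Ch^{-1/2}\|\eta_{j,h}(0)\|^2\le g^C\sqrt m\,h^{-1/2},$$
by Lemmas 1, 4 and 5(i). Replacing $u_h$ by $U$ produces a squared error of at most $g^Cm\,\mathbb E\|u_h-U\|_2^2$. We conclude by Lemma 5(ii), applied conditionally on $\mathcal G_j$. □

PROOF OF THEOREM 1(i). Apply Lemma 6 with $\theta=0$ and $U=\mathbb Eu_{jm}$, divide by $q^2$, and let $q\to0$. Lemmas 1 and 4 give
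$$\mathbb E\|u_h-U\|_2^2\le C\Lambda^{-1}(jm)^{-1/2},\qquad \|U\|_2^2\sim(4\pi Djm)^{-1/2}\quad(j\to\infty).$$
Since $\sigma_m^2\le g^C$, the increment of $E_0^\omega Y_k$ over period $j$ has variance
$$\frac m{\sqrt{4\pi Djm}}\big(\sigma_m^2+O(m^{-1/7})+o_{j\to\infty}(1)\big).$$
The periods excluded from Lemma 6 contribute a bounded amount as $k\to\infty$. Summing over $j$, we find that every limit point of $\sqrt{\pi D/k}\,\mathrm{Var}(E_0^\omega Y_k)$ is within $Cm^{-1/7}$ of $\sigma_m^2$. As $m$ is arbitrary, the limit exists, and
$$|\sigma_m^2-\sigma^2|\le Cm^{-1/7}.\tag{7}$$
□

**6. Comparison on one slab.** Let $z$ be as in Theorem 1. Define $s$ by $L\psi'(s)=aL+z$, and put $a_s=\psi'(s)$. We fix $\delta=10^{-6}$ and $\varepsilon=\delta/20$, and set
$$m=\lfloor s^{-1/500}\rfloor,\qquad n=m\lfloor s^{-4+\delta}/m\rfloor,\qquad \ell=\lceil s^{-3\delta}\rceil.$$
Then $2n\le L\le s^{-4-\delta}$ for large $L$.

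Let $\beta=\sigma z/(DL)=\sigma s(1+O(s))$. With the noise of Lemma 5, let $\mathcal K(t,x;t',y)$ be the fundamental solution of
$$\partial_{t'}\mathcal K=\tfrac D2\partial_y^2\mathcal K-a_s\partial_y\mathcal K+\beta\mathcal K\xi.$$
Its mean is a Gaussian density, which we denote by $G_{t'-t}(y-x)$.

We use the following standard facts [2, 3]. The kernel $\mathcal K$ is positive, depends only on the noise in $[t,t']$, and satisfies the Chapman–Kolmogorov equation. The ratio $\mathcal K/G$ has the law of $\exp\mathcal H_{\beta^4(t'-t)/D}$. When $\beta^4(t'-t)\le1$, its chaos expansion gives
$$\|\mathcal K/G-1\|_{L^p}\le C_p\,\beta(t'-t)^{1/4}.\tag{8}$$
In the same range, $\mathcal K/G$ changes in $L^2$ by at most $C\beta|x-x'|^{1/2}$ when $x$ is replaced by $x'$.

We set $\rho(y)=se^{-sy}1_{y\ge0}$.

PROPOSITION 2. *Let $n\le k\le2n$, $x\in\mathbb Z$ and $|\zeta-x-a_sk|\le\ell\sqrt n$. Then*
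$$\Big\|\sum_ye^{s(y-x)-k\psi(s)}P^\omega_{(0,x)}(Y_k=y)\rho(y-\zeta)-\mathcal K(0,x;k,\zeta)\Big\|\le Cm^{-1/50}G_k(\zeta-x).$$
*The same bound holds when the sum is replaced by $\int\rho(x-x')\mathcal K(0,x';k,\zeta)\,dx'$. Both statements hold from any starting column in $m\mathbb N$.*

PROOF. The statement about the integral follows from the continuity estimate above. For the sum, we take $x=0$, since our estimates do not depend on the position of the cells.

*Step* 1. Let $u=(\zeta-a_sk)/(Dk)$ and $\theta=s+u$, so that $|u|\le C\ell/\sqrt n$. The function
$$Z_t(y)=e^{uy-t(a_su+Du^2/2)}\mathcal K(0,0;t,y)$$
solves the same equation with drift $a_s+Du$. Moreover,
$$k\big(\psi(\theta)-\psi(s)-a_su-Du^2/2\big)=O(s\ell^2).$$
It is therefore enough to prove that
$$\|\langle\mu_k,F\rangle-Z_k(\zeta)\|\le Cm^{-1/50}n^{-1/2},\qquad F(y)=se^{-\theta(y-\zeta)}1_{y\ge\zeta}.\tag{9}$$

Set $\lambda_0(q)=i(a_s+Du)q-Dq^2/2$. We have
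$$\hat Z_k(q)=e^{k\lambda_0(q)}+\beta\int_0^k\!\!\int e^{(k-t)\lambda_0(q)}e^{iqy}Z_t(y)\,\xi(dt,dy).\tag{10}$$
Since $|\lambda-\lambda_0|\le C(s|uq|+sq^2+|q|^3)$, we have, for $|q|\le1/\Lambda$ and $t\le2n$,
$$|e^{t\lambda(q)}-e^{t\lambda_0(q)}|\le C\Lambda^{-1}e^{-cq^2t}.\tag{11}$$

*Step* 2. Let $U_t$ be the part of $Z_t$ with spectrum in $[-1/\Lambda,1/\Lambda]$. We bound
$$\mathcal E=\max_{1\le h\le2n}\sqrt h\ \mathbb E\|u_h-U_h\|_2^2.$$
By (8), $\mathbb E\|Z_t\|_2^2\le Ct^{-1/2}$, so $\mathcal E\le C$ by Lemma 4. For $jm\ge\Lambda^3$ and $t$ in period $j$, (10) and the Itô isometry give
$$\mathbb E\|Z_t-U_{jm}\|_2^2\le Cm^{-1}(jm)^{-1/2}.$$

Decompose $\hat\mu_k(q)-\hat Z_k(q)$ into its mean and its orthogonal increments along $(\mathcal G_j)$. For the periods covered by Lemma 6, apply that lemma with $U=U_{jm}$, and then use (7), (11) and the last display. For the other periods, bound the two increments separately, using Lemmas 3 and 4 and the Itô isometry. For $|q|\le1/\Lambda$ and every $k\le2n$, this gives
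$$\|\hat\mu_k(q)-\hat Z_k(q)\|^2\le\frac C{\Lambda^2}e^{-cq^2k}+C\sum_{l<k}\frac{e^{-cq^2(k-l)}}{\sqrt{l+1}}\Big[g^C(q^2+u^2)+s^2\big(m^{-1/7}+g^C\mathcal E+\chi_l\big)\Big].\tag{12}$$
Here $\chi_l$ is the indicator of $\{l<2\Lambda^3\text{ or }l>k-2m\}$.

Integrate (12) over $|q|\le1/\Lambda$ and multiply by $\sqrt k$. The terms in $q^2$, $u^2$ and $\chi_l$ contribute at most
$$Cg^C(\Lambda^{-1}+u^2\sqrt n)+Cs^2\Lambda^3=o(m^{-1/7}).$$
Since $s^2\sqrt n\le s^{\delta/2}$, we obtain $\mathcal E\le Cm^{-1/7}+Cg^Cs^{\delta/2}\mathcal E$. Hence $\mathcal E\le Cm^{-1/7}$. Put $q_1=m^{1/20}n^{-1/2}$. Returning to (12), we get
$$\|\hat\mu_k(q)-\hat Z_k(q)\|^2\le Cm^{-1/7}\qquad\text{for }|q|\le q_1.\tag{13}$$

*Step* 3. Write both terms of (9) by Fourier inversion. For $|q|\le q_1$,
$$\tilde F(q)=e^{-iq\zeta}\big(1+O(s+(|u|+q_1)/s)\big).$$
By (13), these frequencies contribute at most $Cq_1m^{-1/14}$ to (9).

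The frequencies $|q|>q_1$ contribute to the mean of $\langle\mu_k,F\rangle$ an amount smaller than any power of $n$. The same is true of their contribution to its increments in the columns $l<k/2$. For $l\ge k/2$, the second bound of Lemma 3 and Lemma 4 give a total variance of at most
$$\frac Cn\int_{|q|>q_1}\Big(1+\frac{\theta^2}{q^2}\Big)|\tilde F(q)|^2dq\le\frac Cn\Big(s+\frac{s^2}{q_1}\Big)\le\frac Cn\,m^{-1/20}.$$
The high frequencies of $Z_k(\zeta)$ obey the same bound, by (10) and $\sup_y\|Z_t(y)\|^2\le C/t$. This proves (9). □

**7. Proof of Theorem 1(ii).** Put $z_0=aL+z$. From now on, $\mu_k$ is defined with the tilt $\theta=s$. Then
$$H:=\sum_y\mu_L(y)\rho(y-z_0)=s\,e^{sz_0-L\psi(s)}P_0^\omega(Y_L\ge z_0).$$
Since $1/s\ll\sqrt L$, the local limit theorem gives $\mathbb EH\sim G_L(z_0)$. Also $\beta^4L/D=T$. It thus suffices to prove that
$$H/\mathcal K(0,0;L,z_0)\longrightarrow1\quad\text{in probability.}\tag{14}$$
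We call a nonnegative variable *negligible* if its mean is at most $e^{-c\ell}$.

*Step* 1. Kill the walk if, for some $k$, it moves farther than $\ell$ from $X_{T_k}$ before $T_{k+1}$. A killed path contains a piece of radius at least $\ell/2$. By the renewal decomposition and Lemma 1, the killed paths have negligible tilted weight. We mark the quantities for the killed walk with a minus sign. In particular, $H-H^-$ is negligible.

Let $t_i=in$ for $i<N$, and $t_N=L$, where the last slab has width in $[n,2n)$. Then $N\le2s^{-2\delta}$. Set $\mathfrak h_i(x)=\mathcal K(t_i,x;L,z_0)$ for $i<N$, and $\mathfrak h_N=\delta_{z_0}$. Define
$$H_i=\sum_x\mu^-_{t_i}(x)\mathfrak h_i(x),\qquad H_i'=\sum_x\mu^-_{t_i}(x)\int\rho(x-x')\mathfrak h_i(x')\,dx'.$$
Thus $H_0=\mathcal K(0,0;L,z_0)$ and $H_N'=H^-$. We also set
$$V_i(x)=\int G_{t_{i+1}-t_i}(\zeta-x)\mathfrak h_{i+1}(\zeta)\,d\zeta,\qquad M_i=\sum_x\mu^-_{t_i}(x)V_i(x).$$

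The noise in slab $i$ is independent of $(\mu^-_{t_i},\mathfrak h_{i+1})$. By (8) with $p=12$ and Minkowski's inequality,
$$\mathbb P(H_i<M_i/2)\le Cs^{3\delta}.\tag{15}$$

*Step* 2. By the Markov property and the Chapman–Kolmogorov equation, each of $H'_{i+1}-H_i$ and $H_i'-H_i$ has the form
$$\sum_x\mu^-_{t_i}(x)\int\Delta(x,\zeta)\,\mathfrak h_{i+1}(\zeta)\,d\zeta.$$
Here $\Delta$ is one of the two differences in Proposition 2, taken for the killed walk. That proposition, (1) and Step 1 give, for all $x$ and $\zeta$,
$$\mathbb E|\Delta(x,\zeta)|\le Cm^{-1/50}G_{t_{i+1}-t_i}(\zeta-x)+\tau(\zeta-x),\qquad \sup\tau+\int\tau\le e^{-c\ell}.$$

The kernel $\Delta$ depends only on the columns $[t_i-\ell,t_{i+1})$ and on the auxiliary variables of slab $i$. For $i\ge1$, it is therefore independent of $(\mu^-_{t_i-\ell},\mathfrak h_{i+1})$. Since $s\ell^2\to0$, we have deterministically
$$\mu^-_{t_i}(x)\le2\sum_{|x'-x|\le\ell^2}\mu^-_{t_i-\ell}(x').$$
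A shift by at most $\ell^2$ changes $G_{t_{i+1}-t_i}$ by a factor at most $2$, apart from an error of the same kind as $\tau$. Consequently,
$$\mathbb E\big[|H'_{i+1}-H_i|+|H'_i-H_i|\ \big|\ \mu^-_{t_i-\ell},\mathfrak h_{i+1}\big]\le C\ell^2m^{-1/50}\tilde M_i+\text{negligible},\tag{16}$$
where $\tilde M_i=\sum_x\mu^-_{t_i-\ell}(x)V_i(x)$. The terms involving $\tau$ are negligible because $\mathbb E\sum_x\mu_k(x)\le C$ and $\mathbb E\mathfrak h_{i+1}\le C$. In the last slab, we use the bound on $\sup\tau$ instead.

Between the columns $t_i-\ell$ and $t_i$, the mass that survives moves by at most $\ell^2$, and the mass that is killed is negligible. Hence
$$\tilde M_i\le CM_i+\text{negligible}.$$
For $i=0$, the bound (16) holds directly with $\tilde M_0=M_0$.

*Step* 3. Our choice of $\delta$ ensures that $Ns^{3\delta}\to0$ and $N\ell^2m^{-1/100}\to0$. We combine (15), (16), Markov's inequality and a union bound. With probability tending to one, for every $i<N$,
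$$|H'_{i+1}-H_i|+|H'_i-H_i|\le Cm^{-1/100}H_i+e^{-c\ell}.$$
Iterating these inequalities gives
$$H^-=(1+o(1))H_0+O(e^{-c\ell}).$$

Finally, $H_0=G_L(z_0)e^{\mathcal H_T}$ with $T\le Cs^{-\delta}$. By the limit theorem of [3] for large $T$, and tightness for bounded $T$, we have $H_0\ge\exp(-s^{-2\delta})$ with probability tending to one. Since $\ell\ge s^{-3\delta}$, the additive errors are $o(H_0)$. This proves (14), and hence Theorem 1. Corollary 1 follows from the continuity in law of $\mathcal H_T$ and the same limit theorem. □
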